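\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\I}{\mathrm{I}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Hatami's theorem in the sparse regime, with the optimal error exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hatami's theorem implies that a monotone Boolean function of constant
$p$-biased measure can be made almost surely true by setting boundedly many
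coordinates to $1$ and increasing $p$ slightly. Keevash, Lifshitz, Long and
Minzer asked for a result of this kind for functions of measure $o(1)$.

We prove such a result. If $\mu_p(f)\ge e^{-L}$ and $1-q=(1-p)^{1+\delta}$, then
for any fixed $\eta>0$ there are $L^{O(1)}\eps^{-1/\delta-\eta}$ coordinates
whose restriction to $1$ has $q$-biased measure at least $1-\eps$. The bound is
polylogarithmic in $1/\mu_p(f)$ and independent of $p$ and of the dimension, and
the exponent $1/\delta$ is best possible. As $p\to1$ we also obtain the optimal
exponent $1+1/\delta$ of $L$. The proof follows the minimisers of a logarithmic
Sobolev functional as the bias increases, and uses global hypercontractivity to
pass from constant bias to arbitrary bias.
\end{abstract}

\maketitle

\section{Introduction}

A guiding principle in the study of thresholds is that the measure $\mu_p(f)$ of
a monotone function $f\colon\{0,1\}^n\to\{0,1\}$ can grow slowly with $p$ only
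for a local reason. Friedgut \cite{Fr} established this for graph properties.
For general $f$, Bourgain \cite[Appendix]{Fr} found a bounded set $J$ such that
the restriction $f_{J\to1}$ has noticeably larger measure than $f$, and Hatami
\cite{Ha} showed that $f_{J\to1}$ can be taken to have measure close to $1$.
These theorems concern the \emph{dense} regime, where $\mu_p(f)$ is bounded away
from $0$.

Keevash, Lifshitz, Long and Minzer \cite{KLLM} opened up the \emph{sparse}
regime $\mu_p(f)=o(1)$ with their hypercontractive inequality for global
functions. They proved that if the total influence satisfies
$p\I(f)<K\mu_p(f)$ then some restriction of $O(K)$ coordinates has measure at
least $e^{-O(K)}$. This is a sparse counterpart of Bourgain's theorem. However,
if we know only that $\mu_p(f)\ge e^{-L}$, and may increase $p$ only by a factor
$1+\delta$, then the available value of $K$ is about $L/\delta$, and nothing is
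gained. Their paper ends by asking for a sparse counterpart of Hatami's theorem,
that is, a passage from $\mu_p(f)=o(1)$ to $\mu_q(f)\ge1-\eps$ for suitably
pseudorandom $f$.

\subsection*{Main result}

We show that every monotone function makes this passage after a small
restriction. To treat all $p$ at once, we measure the increase of the bias by
\begin{equation}\label{eq:pq}
1-q=(1-p)^{1+\delta}.
\end{equation}
Thus $q\le(1+\delta)p$, with asymptotic equality for small $p$.

\begin{thm}\label{thm:main}
For any $\delta,\eta>0$ there is $C>0$ such that the following holds. Let
$p,q\in(0,1)$ satisfy \eqref{eq:pq}, let $L\ge2$ and $\eps\in(0,1)$, and let $f$
be a monotone Boolean function with $\mu_p(f)\ge e^{-L}$. Then there is a set
$J$ with
\[
|J|\le L^{C}\,\eps^{-1/\delta-\eta}
\qquad\text{and}\qquad
\mu_q(f_{J\to1})\ge1-\eps .
\]
\end{thm}

The anti-tribes function requires $|J|$ to be of order at least
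$L^{1+1/\delta}\eps^{-1/\delta}$ (see Example \ref{ex:tribes}). So polynomial
dependence on $L$ is necessary, and the exponent $1/\delta$ of $1/\eps$ is
optimal for every $p$ and $\delta$. To our knowledge this exponent is new even
when $\mu_p(f)=\frac12$.

\subsection{The exponent of $L$}

Our method also finds the correct power of $L$ when the bias is close to $1$. By
complementation, this is the setting of decreasing events at small density.

\begin{thm}\label{thm:large}
Let $\frac12<p<q<1$ satisfy \eqref{eq:pq} and let
$\theta>1/\big((1+\delta)^{2p-1}-1\big)$. There is $C=C(p,\delta,\theta)$ such
that for any $L\ge1$, $\eps\in(0,1)$ and monotone Boolean $f$ with
$\mu_p(f)\ge e^{-L}$, some set $J$ has
\[
|J|\le CL\,(L/\eps)^{\theta}
\qquad\text{and}\qquad
\mu_q(f_{J\to1})\ge1-\eps .
\]
\end{thm}

The bound on $\theta$ tends to $1/\delta$ as $p\to1$, so in this limit
anti-tribes is extremal for both exponents. We expect the same for every $p$,
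but have not proved it.

\subsection{Sharp thresholds}

Let $p_c$ be the critical probability of $f$, so $\mu_{p_c}(f)=\frac12$. By
\cite[Theorem 1.6]{KLLM}, if $f$ is `$M$-global' throughout $[p,p_c]$ and
$\mu_p(f)\ge e^{-M/C}$ then $p_c\le M^Cp$. Taking $\eps=10^{-4}$ in Theorem
\ref{thm:main} replaces the factor $M^C$ by $1+\delta$.

\begin{cor}\label{cor:threshold}
For any $\delta>0$ there is $c>0$ such that the following holds for $M\ge1/c$.
Let $f$ be a non-constant monotone Boolean function with
$\mu_{p_c}(f_{J\to1})\le0.999$ whenever $|J|\le M$. If $\mu_p(f)\ge\exp(-M^c)$
then $p_c\le(1+\delta)p$.
\end{cor}

The pseudorandomness assumption here is weaker than $M$-globalness, and is made
only at $p_c$. The price is the term $M^c$ in place of $M/C$, which Example
\ref{ex:tribes} shows to be unavoidable.

\subsection{Related work and methods}

In the dense regime, Liu and Meng \cite{LM} recently proved Friedgut's
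conjecture that monotone functions with $p\I(f)\le K$ are $\eps$-close to
monotone DNFs of bounded width, and the note of Filmus and Minzer \cite{FM}
gives the optimal width $2^{O(K/\eps)}$. Applied directly to our problem, such
results give bounds that are exponential in $L$. Kahn and Kalai
\cite[Conjecture 6]{KK} proposed that sparse functions of nearly minimal
influence should be boosted by $O(L)$ coordinates, and Theorem \ref{thm:main}
is in the spirit of their proposal.

Our proof has three steps. The first two take place at constant bias.

\begin{itemize}
\item \emph{From sparse to dense.} Choosing influential coordinates of $f$
cannot succeed. Indeed, if $f$ is the OR of exponentially many copies of
anti-tribes, then every coordinate has exponentially small relative influence,
and we must first commit to one copy. We therefore work with the measure
supported on $\{f=1\}$ that minimises energy minus a multiple of entropy. The
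entropy term forces the minimiser to make such commitments. We show that either
the minimiser has an influential coordinate, or the minimum falls rapidly as the
bias grows.

\item \emph{From dense to almost sure.} We apply hypercontractivity close to
$L^1$ to the directed noise operator, which identifies the exponent $1/\delta$.

\item \emph{Transference.} We run the constant bias result inside a random set
of density $O(p)$. Global hypercontractivity and spread measures then let us
remove the dependence on this random set, with an arbitrarily small relative
loss in the bias.
\end{itemize}

Several ingredients have precedents. Minimisers of logarithmic Sobolev
functionals go back to Rothaus \cite{Rot}. Deriving influence bounds from the
logarithmic Sobolev inequality and Jensen's inequality is due to Falik and
Samorodnitsky \cite{FS} and Rossignol \cite{Ros}. The link between
hypercontractivity and contraction of entropy is due to Ahlswede and G\'acs
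\cite{AG}, and the directed noise operator was applied to thresholds by Lifshitz
\cite{Lif} and in \cite{KLLM}. Passing to a spread measure by conditioning on a
maximal core is a device from the work on sunflowers \cite{ALWZ}.

Section \ref{sec:not} lists the three results that we quote. The three steps
above occupy Sections \ref{sec:sparse}, \ref{sec:dense} and \ref{sec:transfer},
the last of which also contains the sharpness example. We finish with some open
problems.

\section{Notations}\label{sec:not}

We identify $\{0,1\}^n$ with the subsets of $[n]$ and write $\mu_t$ for the
$t$-biased measure. Logarithms are natural and $0\log0=0$. We regard
$f_{J\to1}(x)=f(x\cup J)$ as a function on the whole cube. For monotone Boolean
$f$ the influences at bias $t$ are $\I_i(f)=\mu_t(f_{i\to1}-f_{i\to0})$, and the
Margulis--Russo formula says $\I(f):=\sum_i\I_i(f)=\frac{d}{dt}\mu_t(f)$. The
$t$-biased characters are $\chi^t_S=\prod_{i\in S}\chi^t(x_i)$, where
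$\chi^t(x)=(x-t)/\sqrt{t(1-t)}$, and
$\Stab_\rho(g)=\sum_S\rho^{|S|}\hat g(S)^2$. For $h\ge0$ we write
$\Ent(h)=\E[h\log h]-\E[h]\log\E[h]$.

The \emph{thinning} $Z^{(\tau)}$ of a set $Z$ keeps each element independently
with probability $\tau$. A random set $Z$ is \emph{$r$-spread} if
$\Pr[S\subset Z]\le r^{|S|}$ for every $S$.

The first quoted result is the biased logarithmic Sobolev inequality
\cite[Theorem A.2]{DS}. Let
\[
\alpha(t)=\frac{1-2t}{\log((1-t)/t)},\qquad \alpha(\tfrac12)=\tfrac12 .
\]
This is a smooth function from $(0,1)$ to $(0,\frac12]$.

\begin{thm}\label{thm:lsi}
Any real function $\psi$ on $(\{0,1\}^n,\mu_t)$ satisfies
$\alpha(t)\Ent(\psi^2)\le\cE(\psi)$, where
\[
\cE(\psi):=t(1-t)\sum_i\|\psi_{i\to1}-\psi_{i\to0}\|_2^2 .
\]
\end{thm}

Note that $\cE(\psi)=\Var(\psi)$ when $n=1$. The second result is the noise
sensitivity of global functions. It is the contrapositive of
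\cite[Theorem 6.1]{KLLM}, applied with error parameter $e^{-k}/2$.

\begin{thm}\label{thm:kllm}
For any $\rho\in(0,1)$ there is $C>0$ such that the following holds for
$t\le\frac12$ and $k\ge1$. If $g$ is a non-zero Boolean function on
$(\{0,1\}^n,\mu_t)$ with $\Stab_\rho(g)\ge e^{-k}\mu_t(g)$, then
$\mu_t(g_{K\to1})\ge e^{-Ck}$ for some (possibly empty) set $K$ with
$|K|\le Ck$.
\end{thm}

The third is the spread lemma of \cite{ALWZ,FKNP}. The dependence on $\eps$
stated here follows from \cite{Be}.

\begin{thm}\label{thm:spread}
There is an absolute constant $C_0\ge1$ such that the following holds for
$M\ge2$ and $\eps\in(0,1)$. Let $W$ be a $\vartheta$-spread random subset of a
finite set $Z$, with $|W|\le M$, and let
$C_0\vartheta\log(M/\eps)\le\tau\le1$. Then with probability at least $1-\eps$
the set $Z^{(\tau)}$ contains a member of the support of $W$.
\end{thm}

\section{From sparse to dense}\label{sec:sparse}

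In this section we prove the following result for fixed biases.

\begin{thm}\label{thm:flow}
Let $0<a<b<1$, let
$\Gamma=\exp\big(\int_a^b\frac{\alpha(t)}{t(1-t)}\,dt\big)$ and let
$\theta>1/(\Gamma-1)$. There is $C=C(a,b,\theta)$ such that for any $L\ge1$,
$\eps\in(0,1)$ and monotone Boolean $f$ with $\mu_a(f)\ge e^{-L}$, some set $J$
has $|J|\le CL(L/\eps)^\theta$ and $\mu_b(f_{J\to1})\ge1-\eps$.
\end{thm}

Theorem \ref{thm:large} is a special case. Indeed, for $t\ge p>\frac12$ we have
$\alpha(t)/t\ge(2p-1)/\log\frac1{1-t}$, so taking $a=p$ and $b=q$ gives
$\Gamma\ge(1+\delta)^{2p-1}$.

\subsection{The variational problem}

Fix $\beta\in(0,1)$ and put $\kappa=\kappa(t)=\beta\alpha(t)$, so that
$1-2\kappa\ge1-\beta$. Given a probability measure $\pi$ on the cube and a bias
$t$, we write $\psi=\sqrt{\pi/\mu_t}$ and define
\[
\cF_t(\pi)=\cE(\psi)-\kappa\,\Ent(\psi^2).
\]
All norms and expectations in this section refer to $\mu_t$. By Theorem
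\ref{thm:lsi},
\begin{equation}\label{eq:coercive}
(1-\beta)\alpha(t)\,\Ent(\psi^2)\le\cF_t(\pi)\le\cE(\psi).
\end{equation}
We call a pair $(J,\pi)$ \emph{admissible} if $\pi$ is supported on
$\{f_{J\to1}=1\}$. We call it \emph{$(t,\lambda)$-optimal} if it minimises
$\cF_t(\pi)+\lambda|J|$ among admissible pairs. Optimal pairs exist by
compactness.

When a coordinate $i$ is understood, we write $\psi_0,\psi_1$ for the two
restrictions of $\psi$, as functions of the other coordinates, and set
\[
d=\psi_1-\psi_0,\qquad \Delta_i=\|d\|_2^2,\qquad P_i=\ip{\psi_0}{d}.
\]

\begin{lem}\label{lem:opt}
If $(J,\pi)$ is $(t,\lambda)$-optimal then $\psi$ is monotone, and
$\Delta_i\le\lambda/\big((1-\beta)t(1-t)\big)$ for every $i$.
\end{lem}

\begin{proof}
Fix $i$. On each edge in direction $i$, the function $\psi$ gives a vector
$v=(v_0,v_1)$ in the non-negative quadrant of the plane $L^2(\{0,1\},\mu_t)$. To
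\emph{flatten} $v$ is to replace it by the constant function $\|v\|_2$. We
consider two operations: (A) flatten those $v$ with $v_0>v_1$, and (B) flatten
every $v$.

Each operation is a map of the quadrant that preserves norms and does not
increase the angle between any two vectors, so it is $1$-Lipschitz. Hence it
preserves $\|\psi\|_2$ and does not increase $\Delta_j$ for $j\ne i$. Let
$D=\E[\Var(v)1_{v\text{ is flattened}}]$. The term $t(1-t)\Delta_i$ of
$\cE(\psi)$ decreases by $D$. The entropy $\Ent(\psi^2)$ decreases by
$\E[\Ent(v^2)1_{v\text{ is flattened}}]$, which is at most $D/\alpha(t)$ by the
case $n=1$ of Theorem \ref{thm:lsi}. So $\cF_t$ decreases by at least
$(1-\beta)D$.

Operation (A) preserves admissibility, as $f$ is monotone. Therefore $D=0$ for
(A), that is, $\psi_0\le\psi_1$. After operation (B) the measure is admissible
with $J\cup\{i\}$, and $D=t(1-t)\Delta_i$, so
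$(1-\beta)t(1-t)\Delta_i\le\lambda$.
\end{proof}

The next lemma is the heart of the argument. It says that if $\Delta_i$ is small
then $P_i$ exceeds $\Delta_i$ by a logarithmic factor. We prove it by using the
derivative of the minimiser as a competitor to the minimiser.

\begin{lem}\label{lem:key}
Let $(J,\pi)$ be $(t,\lambda)$-optimal, suppose $\Delta_i>0$, and let
$R=P_i/\Delta_i$. Then
\[
(1-2\kappa)R+2\kappa+2\kappa\log(1+R)\ge\kappa\log(1/\Delta_i).
\]
\end{lem}

\begin{proof}
Write $F=\cF_t(\pi)$, $\Delta=\Delta_i$ and $P=P_i$. Let
$N=\sum_j(\mathrm{id}-\E_j)$, where $\E_j$ averages over coordinate $j$, and let
$N'$ be the same sum over $j\ne i$. These operators are self-adjoint and
$\cE(\psi)=\ip{\psi}{N\psi}$. By optimality and homogeneity, every
$\varphi\ge0$ that vanishes outside the support of $\psi$ satisfies
\begin{equation}\label{eq:min}
\ip{\varphi}{N\varphi}\ge F\|\varphi\|_2^2+\kappa\,\Ent(\varphi^2),
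\end{equation}
with equality for $\varphi=\psi$. Differentiating at $\psi$, we see that
\[
\Phi:=F\psi+\kappa\psi\log\psi^2-N\psi
\]
vanishes on the support of $\psi$. Restricting the definition of $\Phi$ to
$x_i=1$ and to $x_i=0$ gives
\begin{align}
N'\psi_1&=F\psi_1+\kappa\psi_1\log\psi_1^2-(1-t)d-\Phi_1,\label{eq:EL1}\\
N'\psi_0&=F\psi_0+\kappa\psi_0\log\psi_0^2+td-\Phi_0.\label{eq:EL0}
\end{align}
Since $0\le\psi_0\le\psi_1$ by Lemma \ref{lem:opt}, we have
$\psi_0\Phi_1=d\,\Phi_1=0$ and $d\,\Phi_0=\psi_1\Phi_0$. Wherever $\psi_0>0$ we
also have
\begin{equation}\label{eq:log}
\psi_0\log(\psi_1/\psi_0)\le d\le\psi_1\log(\psi_1/\psi_0).
\end{equation}
Below, a product with a factor $\psi_0$ is read as $0$ where $\psi_0=0$.

Substituting \eqref{eq:EL1} and \eqref{eq:EL0} into
$\ip{\psi_0}{N'\psi_1}=\ip{\psi_1}{N'\psi_0}$ and using \eqref{eq:log}, we
obtain
\[
\ip{\psi_1}{\Phi_0}=P+t\Delta-2\kappa\,\E[\psi_0\psi_1\log(\psi_1/\psi_0)]
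\le(1-2\kappa)P+t\Delta .
\]
Next we subtract \eqref{eq:EL0} from \eqref{eq:EL1} and take the inner product
with $d$. This gives
\begin{align*}
\ip{d}{N'd}
&=F\Delta+\kappa\,\E[d^2\log\psi_1^2]
 +2\kappa\,\E[d\,\psi_0\log(\psi_1/\psi_0)]-\Delta+\ip{\psi_1}{\Phi_0}\\
&\le F\Delta+\kappa\,\E[d^2\log\psi_1^2]+2\kappa\Delta-(1-t)\Delta+(1-2\kappa)P .
\end{align*}
On the other hand, we may apply \eqref{eq:min} to $\varphi=x_id$, which has
$\|\varphi\|_2^2=t\Delta$. After dividing by $t$ this reads
\[
\ip{d}{N'd}+(1-t)\Delta\ge F\Delta+\kappa\,\E[d^2\log d^2]
+\kappa\Delta\log\frac1{t\Delta}.
\]
When we compare the last two displays the term $F\Delta$ cancels, leaving
\[
(1-2\kappa)P+2\kappa\Delta+2\kappa\,\E[d^2\log(\psi_1/d)]
\ge\kappa\Delta\log(1/\Delta).
\]
Finally, Jensen's inequality for the density $d^2/\Delta$ gives
\[
\E[d^2\log(\psi_1/d)]\le\Delta\log\big(\ip{d}{\psi_1}/\Delta\big)
=\Delta\log(1+R).\qedhere
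\]
\end{proof}

\subsection{Increasing the bias}

\begin{lem}\label{lem:decay}
There is $\ell_*=\ell_*(a,b,\beta)$ such that if $t\in[a,b]$, $\ell\ge\ell_*$
and $(J,\pi)$ is $(t,e^{-\ell})$-optimal, then, with $\pi$ held fixed,
\[
\frac{\partial}{\partial t}\cF_t(\pi)
\le-\frac{\beta^2\alpha(t)}{t(1-t)}\,\ell\,\cF_t(\pi).
\]
\end{lem}

\begin{proof}
Implicit constants depend only on $a,b,\beta$. In terms of $\pi$ we have
\[
\cE(\psi)=\sum_i\sum_{x\not\ni i}
\Big(\sqrt{t\,\pi(x)}-\sqrt{(1-t)\,\pi(x\cup\{i\})}\Big)^2,
\qquad
\Ent(\psi^2)=\sum_x\pi(x)\log\frac{\pi(x)}{\mu_t(x)} .
\]
The derivatives of these expressions in $t$ are $-\sum_i(P_i+t\Delta_i)$ and
$-\sum_i(2P_i+\Delta_i)$ respectively. As $\kappa'(t)=O(1)$ and
$\Ent(\psi^2)=O(\cE(\psi))$, it follows that
\[
\frac{\partial}{\partial t}\cF_t(\pi)=-(1-2\kappa)\sum_iP_i+O(\cE(\psi)).
\]
We claim that $(1-2\kappa)P_i\ge(\kappa\ell-O(\log\ell))\Delta_i$ for each $i$.
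For large $\ell$ this is clear if $P_i\ge\ell^2\Delta_i$. Otherwise it follows
from Lemma \ref{lem:key}, since $\log(1/\Delta_i)\ge\ell-O(1)$ by Lemma
\ref{lem:opt}. Summing over $i$, for large $\ell$ we get
\[
\frac{\partial}{\partial t}\cF_t(\pi)
\le-\Big(\frac{\kappa\ell}{t(1-t)}-O(\log\ell)\Big)\cE(\psi)
\le-\frac{\beta\kappa\ell}{t(1-t)}\,\cE(\psi),
\]
and we conclude by \eqref{eq:coercive}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flow}]
Choose $\beta<1$ and $a_1\in(a,b)$ so that the function
$\omega(t)=\beta^2\alpha(t)/(t(1-t))$ satisfies
$\exp(\int_{a_1}^b\omega)\ge1+1/\theta$. The Mean Value Theorem, applied to
$\log\mu_t(f)$, gives a bias $a_0\in[a,a_1]$ at which
$\I(f)\le C_1L\,\mu_{a_0}(f)$, where $C_1=1/(a_1-a)$. If $\pi_0$ is $\mu_{a_0}$
conditioned on $f=1$ then $\cF_{a_0}(\pi_0)\le C_1L$ by \eqref{eq:coercive}.

Given $\ell_0\ge\ell_*$, for $t\in[a_0,b]$ we define
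\[
\ell(t)=\ell_0\exp\Big(\int_{a_0}^t\omega\Big),
\qquad
V(t)=\min_{(J,\pi)\text{ admissible}}\big(e^{\ell(t)}\cF_t(\pi)+|J|\big).
\]
Then $V$ is continuous, and a pair attaining $V(t)$ is
$(t,e^{-\ell(t)})$-optimal. Since $\ell'=\omega\ell$, Lemma \ref{lem:decay}
shows that for this pair the function $s\mapsto e^{\ell(s)}\cF_s(\pi)+|J|$ has
non-positive derivative at $s=t$. This function is an upper bound for $V$ and
agrees with it at $t$. Hence the upper right Dini derivative of $V$ is
non-positive on $[a_0,b)$, so $V$ is non-increasing, and
\[
V(b)\le V(a_0)\le C_1Le^{\ell_0}.
\]

Let $(J,\pi)$ attain $V(b)$. Then $|J|\le C_1Le^{\ell_0}$. Also
$\cF_b(\pi)\le C_1Le^{-\ell_0/\theta}$, as $\ell(b)\ge(1+1/\theta)\ell_0$. Since
$\pi$ is supported on $\{f_{J\to1}=1\}$, Jensen's inequality and
\eqref{eq:coercive} give
\[
1-\mu_b(f_{J\to1})\le\log\frac1{\mu_b(f_{J\to1})}\le\Ent(\psi^2)
\le\frac{C_1Le^{-\ell_0/\theta}}{(1-\beta)\alpha(b)} .
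\]
It remains to take $e^{\ell_0}=C_2(L/\eps)^\theta$ with $C_2$ sufficiently
large.
\end{proof}

\section{From dense to almost sure}\label{sec:dense}

Let $0<a<t\le\frac12$, let $Y\sim\mu_t$ and let $X=Y^{(a/t)}$, so that
$X\sim\mu_a$. The directed noise operator is $\T h(x)=\E[h(Y)\mid X=x]$. In the
next two lemmas we assume that $\gamma,\nu\in(0,1)$ satisfy
\begin{equation}\label{eq:nu}
1-\nu\ge(1+\gamma)a^{-\gamma}\cdot\frac at .
\end{equation}
For small $\gamma$ this allows $\nu$ to be close to $1-a/t$.

\begin{lem}\label{lem:hyp}
Any $h\colon\{0,1\}^n\to[0,1]$ satisfies
$\E_{\mu_a}[(\T h)^{1+\gamma}]\le\mu_t(h)^{1+\gamma\nu}$.
\end{lem}

\begin{proof}
Let $r=(1+\gamma)/(1+\gamma\nu)$, so that $1<r<1+\gamma$. As $h^r\le h$, it
suffices to show $\|\T h\|_{L^{1+\gamma}(\mu_a)}\le\|h\|_{L^r(\mu_t)}$ for all
$h\ge0$. By the usual tensorisation via Minkowski's inequality we may assume
$n=1$, and by scaling that $\mu_t(h)=1$.

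Let $g=\T h$. Then $\mu_a(g)=1$ and $0\le g\le1/a$. If $h\mu_t$ is the Bernoulli
law with mean $y$ then $g\mu_a$ is the Bernoulli law with mean $(a/t)y$, so
convexity of relative entropy gives $\Ent(g)\le(a/t)\Ent(h)$. For
$0\le z\le1/a$ we have
\[
z^{1+\gamma}-1-(1+\gamma)(z-1)\le\gamma(1+\gamma)a^{-\gamma}(z\log z-z+1),
\]
since both sides vanish to first order at $z=1$ and their second derivatives
satisfy the same inequality. Substituting $z=g$ and taking expectations, we get
\[
\log\|g\|_{1+\gamma}\le\gamma a^{-\gamma}\Ent(g)
\le\frac{\gamma(1-\nu)}{1+\gamma}\Ent(h)
=\Big(1-\frac1r\Big)\Ent(h)\le\log\|h\|_r ,
\]
where the last step is Jensen's inequality for the density $h$.
\end{proof}

\begin{lem}\label{lem:inf}
Let $f$ be a monotone Boolean function and $m=1-\mu_t(f)$. Then the influences
of $f$ at bias $t$ satisfy
\[
\sum_i\I_i(f)^{1+\gamma\nu}\ge\mu_a(f)\,(m/4)^{1+\gamma}.
\]
\end{lem}

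\begin{proof}
We may assume $m>0$. We work under $\mu_a$. Let $\phi=\T(1-f)$, which is
decreasing, has mean $m$, and vanishes on $\{f=1\}$. Let
$g=\max(\sqrt\phi-\sqrt m/2,\,0)$. By the triangle inequality
$\|g\|_2\ge\sqrt m/2$. As $g$ vanishes on $\{f=1\}$, Cauchy--Schwarz gives
$\E[g]^2\le(1-\mu_a(f))\E[g^2]$. Thus $\Var(g)\ge\mu_a(f)m/4$.

Let $d_i=\phi_{i\to0}-\phi_{i\to1}$, so that
$d_i=\frac{1-t}{1-a}\T(f_{i\to1}-f_{i\to0})$. We claim that
\[
(g_{i\to0}-g_{i\to1})^2\le d_i\min(1,4d_i/m)\le(4/m)^\gamma d_i^{1+\gamma}.
\]
Indeed, the left side is $0$ unless $\phi_{i\to0}>m/4$, in which case it is at
most $d_i^2/\phi_{i\to0}$. Now the Poincar\'e inequality and Lemma \ref{lem:hyp}
give
\[
\mu_a(f)\frac m4\le\Var(g)\le\sum_i\E[(g_{i\to0}-g_{i\to1})^2]
\le\Big(\frac4m\Big)^{\gamma}\sum_i\I_i(f)^{1+\gamma\nu}.\qedhere
\]
\end{proof}

We can now prove the constant bias statement that we will transfer.

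\begin{prop}\label{prop:const}
Let $0<a<b\le\frac12$ and $\theta>a/(b-a)$. There is $C=C(a,b,\theta)\ge1$ such
that for any $L\ge2$, $\eps\in(0,1)$ and monotone Boolean $f$ with
$\mu_a(f)\ge e^{-L}$, some set $J$ has $|J|\le L^C\eps^{-\theta}$ and
$\mu_b(f_{J\to1})\ge1-\eps$.
\end{prop}

\begin{proof}
Choose $a'\in(a,b)$ with $\theta>a'/(b-a')$. By Theorem \ref{thm:flow}, after
setting $L^{O(1)}$ coordinates to $1$ we have $\mu_{a'}(f)\ge\frac12$. Renaming
$a'$ as $a$, it therefore suffices to find $J$ of size $O(\eps^{-\theta})$ when
$\mu_a(f)\ge\frac12$. We may also assume $\eps\le\frac12$.

Fix $b_0\in(a,b)$ and $\gamma,\nu\in(0,1)$ such that $1/\nu-1<\theta$ and
\eqref{eq:nu} holds for all $t\in[b_0,b]$. Let $H=\log(1/\eps)/(b-b_0)$ and
define
\[
m_J(t)=1-\mu_t(f_{J\to1}),
\qquad
\Psi(J)=\min_{t\in[b_0,b]}m_J(t)\,e^{H(t-b_0)} .
\]
Note that $m_J(b)\le\Psi(J)\le1$.

Suppose $m_J(b)>\eps$. Then $m_J(b)e^{H(b-b_0)}>1$, so the minimum is attained
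at some $t<b$. Write $m=m_J(t)>\eps$. The derivative at $t$ of the function
being minimised is non-negative, which by Margulis--Russo says
$\I(f_{J\to1})\le Hm$. By Lemma \ref{lem:inf}, some $i$ has
$\I_i(f_{J\to1})^{\gamma\nu}\ge(m/4)^\gamma/(8H)$. Since
$m_{J\cup\{i\}}(t)=m-(1-t)\I_i(f_{J\to1})$, we deduce that
\[
\Psi(J\cup\{i\})\le(1-\xi)\Psi(J),
\qquad\text{where}\quad
\xi=\tfrac12(8H)^{-1/(\gamma\nu)}4^{-1/\nu}\eps^{1/\nu-1}.
\]
Starting from $J=\emptyset$, we therefore reach $m_J(b)\le\eps$ within
$\lceil\xi^{-1}\log(1/\eps)\rceil=O(\eps^{-\theta})$ steps.
\end{proof}

\section{Transference to arbitrary bias}\label{sec:transfer}

\subsection{Thinning spread sets}

We will need the fact that a strong thinning of a spread set is dominated by a
product measure of almost the same density. Questions of this kind were raised
by Talagrand (see \cite[Section 4]{Tr}). The following lemma is a close relative
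of Li's theorem \cite{Li} that an $r$-spread set can be covered by two dependent
samples from $\mu_r$. We claim no novelty for its Fourier-analytic method, and
include the proof because we need the constant.

\begin{lem}\label{lem:dom}
Let $Z$ be an $r$-spread random subset of $[n]$, and let $\tau,q\in(0,1)$
satisfy $\frac q{1-q}\ge\frac{r\tau}{1-\tau}$. Then $\E f(Z^{(\tau)})\le\mu_q(f)$
for every monotone Boolean $f$.
\end{lem}

\begin{proof}
Write $A=\E f(Z^{(\tau)})$ and $B=\mu_q(f)$. Let
$c=\sqrt{\tau(1-q)/((1-\tau)q)}$, so that $c^2r\le1$ and
$1+c\,\chi^\tau(1)\chi^q(0)=0$. For $U\subset[n]$, let $\hat f_U(S)$ denote the
$\tau$-biased Fourier coefficients of the restriction of $f$ to subsets of $U$.
Let $\hat f(S)$ denote the $q$-biased coefficients of $f$.

For all $y\subset U$ and $x\subset[n]$ we have
\[
f(y)\,(1-f(x))\prod_{i\in U}\big(1+c\,\chi^\tau(y_i)\chi^q(x_i)\big)=0,
\]
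because the product vanishes unless $y\subset x$, and $f$ is monotone. Expanding
the product and averaging over independent $y=U^{(\tau)}$ and $x\sim\mu_q$ gives
\[
\hat f_U(\emptyset)(1-B)=\sum_{\emptyset\ne S\subset U}c^{|S|}\hat f_U(S)\hat f(S).
\]
We average this over $U=Z$. By Cauchy--Schwarz and Parseval,
\[
A^2(1-B)^2\le
\E\Big[\sum_{\emptyset\ne S\subset Z}\hat f_Z(S)^2\Big]
\sum_{S\ne\emptyset}c^{2|S|}\Pr[S\subset Z]\,\hat f(S)^2
\le A(1-A)\,B(1-B).
\]
This is impossible if $A>B$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $\zeta\in(0,1)$ so small that $\Lambda:=(1+\delta)(1+\zeta)^{-5}$ exceeds
$1$ and there is $\theta$ with $1/(\Lambda-1)<\theta<1/\delta+\eta$. Let
\[
b=\frac{\zeta}{(1+\zeta)^2},\qquad a=\frac b\Lambda,\qquad \tau=(1+\zeta)b .
\]
Then $\theta>a/(b-a)$ and $1/(1-\tau)=1+\zeta$. All constants below depend only
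on $\delta$ and $\eta$.

If we replace each coordinate by the OR of $m$ new coordinates, then $p,q$ are
replaced by $p'=1-(1-p)^{1/m}$ and $q'=1-(1-q)^{1/m}$. Setting a new coordinate
to $1$ has the same effect as setting the corresponding old one to $1$. As
$m\to\infty$ we have $p'\to0$ and $q'/p'\to1+\delta$. So we may assume
\[
p\le a/4\qquad\text{and}\qquad q\ge(1+\delta)p/(1+\zeta).
\]
Let $r_0=p/a$ and $r_1=(1+\zeta)r_0\le\frac12$. Let $Z_1\sim\mu_{r_1}$ and
$Z_0=Z_1^{(r_0/r_1)}$. Then $Z_0\sim\mu_{r_0}$ and $Z_0^{(a)}\sim\mu_p$.

\medskip
\emph{Step 1: restrictions inside a random set.}
Call $z\subset[n]$ \emph{good} if $\E f(z^{(a)})\ge e^{-2L}$. Then
$\Pr[Z_0\text{ is good}]\ge e^{-L}-e^{-2L}\ge e^{-2L}$. For each good $z$,
Proposition \ref{prop:const}, applied in the cube of subsets of $z$, gives
$J(z)\subset z$ with
\[
|J(z)|\le M:=(2L)^{C}(2/\eps)^{\theta}
\qquad\text{and}\qquad
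\E f\big(J(z)\cup z^{(b)}\big)\ge1-\eps/2 .
\]
For $S\subset[n]$, let $D_S$ be the event that $Z_0$ is good and
$S\subset J(Z_0)$. Note that
\begin{equation}\label{eq:sumD}
\sum_S\Pr[D_S]\le2^M .
\end{equation}

\medskip
\emph{Step 2: passing to a stable core.}
Call $z$ \emph{rich} if $\Pr[Z_0\text{ is good}\mid Z_1=z]\ge e^{-3L}$. As
before, $\Pr[Z_1\text{ is rich}]\ge e^{-3L}$. Let
$\vartheta=\zeta b/(C_0\log(2M/\eps))$. For each rich $z$, choose $S=S(z)$ to
maximise $\vartheta^{-|S|}\Pr[D_S\mid Z_1=z]$. Comparison with the empty set
shows that $|S|\le M$ and
\begin{equation}\label{eq:core}
\Pr[D_S\mid Z_1=z]\ge e^{-3L}\vartheta^M .
\end{equation}
We claim that
\begin{equation}\label{eq:works}
\E f\big(S\cup z^{(\tau)}\big)\ge1-\eps .
\end{equation}
By maximality, conditional on $Z_1=z$ and $D_S$ the set $J(Z_0)\setminus S$ is
$\vartheta$-spread. So by Theorem \ref{thm:spread}, with probability at least
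$1-\eps/2$ the set $U=z^{(\zeta b)}$ contains $J(z')\setminus S$ for some good
$z'\subset z$. Given such $U$ and $z'$, an independent thinning $U'=z^{(b)}$
satisfies $f(J(z')\cup U')=1$ with probability at least $1-\eps/2$. Hence
$\E f(S\cup U\cup U')\ge1-\eps$. As $U\cup U'$ is a thinning of $z$ at rate at
most $\tau$, this proves \eqref{eq:works}.

\medskip
\emph{Step 3: fixing one core.}
Let $E_S$ be the event that $Z_1$ is rich and $S(Z_1)=S$. Since
$\sum_S\Pr[E_S]\ge e^{-3L}$, by \eqref{eq:sumD} we can fix $S$ such that
$\Pr[E_S]>0$ and $\Pr[E_S]\ge e^{-3L}2^{-M}\Pr[D_S]$. Let $g$ be the indicator
of $E_S$, as a Boolean function of $Z_1$. The event $D_S$ depends only on $Z_0$,
so Cauchy--Schwarz and \eqref{eq:core} give
\[
\big\|\E[g(Z_1)\mid Z_0]\big\|_2^2\ge\frac{\Pr[D_S\cap E_S]^2}{\Pr[D_S]}
\ge e^{-k}\mu_{r_1}(g),
\qquad\text{where } k=9L+M\log(2/\vartheta^2).
\]
For every $U$ we have
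$\E[\chi^{r_1}_U(Z_1)\mid Z_0]=\rho^{|U|/2}\chi^{r_0}_U(Z_0)$, where
$\rho=\frac{r_0(1-r_1)}{r_1(1-r_0)}\le\frac1{1+\zeta}$. So the left side of the
last display equals $\Stab_\rho(g)$, which is at most $\Stab_{1/(1+\zeta)}(g)$.
By Theorem \ref{thm:kllm}, some restriction of $O(k)$ coordinates to $1$ gives
$g$ measure at least $e^{-O(k)}$. Consequently, if we choose $K$ to maximise
$(1+\zeta)^{-|K|}\mu_{r_1}(g_{K\to1})$, then $|K|=O(k)$.

\medskip
\emph{Step 4: removing the conditioning.}
Let $Z$ be distributed as $Z_1\setminus K$ conditioned on $E_S$ and
$K\subset Z_1$. For $U$ disjoint from $K$, the maximality of $K$ gives
\[
\Pr[U\subset Z]=r_1^{|U|}\,\frac{\mu_{r_1}(g_{K\cup U\to1})}{\mu_{r_1}(g_{K\to1})}
\le\big((1+\zeta)r_1\big)^{|U|}.
\]
So $Z$ is $r$-spread with $r=(1+\zeta)^2p/a$. Let $J=S\cup K$. By
\eqref{eq:works} and monotonicity, $\E f_{J\to1}(Z^{(\tau)})\ge1-\eps$.
Moreover,
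\[
\frac{r\tau}{1-\tau}=(1+\zeta)^4\Lambda p=\frac{(1+\delta)p}{1+\zeta}\le q .
\]
Lemma \ref{lem:dom} now gives $\mu_q(f_{J\to1})\ge1-\eps$. Finally,
\[
|J|\le M+O(k)\le L^{O(1)}\eps^{-\theta}\log(2/\eps)
\le L^{O(1)}\eps^{-1/\delta-\eta}.\qedhere
\]
\end{proof}

\subsection{Sharpness example}

\begin{example}\label{ex:tribes}
Let $p,q$ satisfy \eqref{eq:pq}, let $L\ge2$ and $\eps\le\frac12$, and suppose
that $y_0:=(16\eps/L)^{1/\delta}$ is at most $(1-p)/2$. Let $w$ be the largest
integer such that $y:=(1-p)^w\ge y_0$. Then $w\ge1$ and
$y<y_0/(1-p)\le\frac12$. Let $s=\lfloor L/(2y)\rfloor\ge L/(4y)$, and let $f$ be
the anti-tribes function, the AND of $s$ ORs on disjoint sets of $w$
coordinates. Then $\mu_p(f)=(1-y)^s\ge e^{-2ys}\ge e^{-L}$.

If $|J|\le s/2$ then $J$ misses at least $s/2$ of these sets. As
$(1-q)^w=y^{1+\delta}$, we get
\[
\mu_q(f_{J\to1})\le\exp(-sy^{1+\delta}/2)\le\exp(-Ly^\delta/8)
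\le e^{-2\eps}<1-\eps .
\]
Hence any $J$ with $\mu_q(f_{J\to1})\ge1-\eps$ has
\[
|J|>\frac s2\ge\frac{(1-p)L}{8}\Big(\frac{L}{16\eps}\Big)^{1/\delta}.
\]
\end{example}

\section{Concluding remarks}

The main question left open is whether Theorem \ref{thm:main} holds with
$|J|=O(L(L/\eps)^{1/\delta+\eta})$ for every $p$, matching Example
\ref{ex:tribes}. The transference argument loses only logarithmic factors, so it
would be enough to prove this at small constant bias. The loss in our proof
occurs in Theorem \ref{thm:lsi}, which is asymptotically tight for the event
that a block of coordinates is empty only when $t\to1$.

There may even be an exact statement behind these results. For a fixed integer
$w\ge1$ and a non-zero monotone Boolean function $f$, is
\[
\min_J\Big(|J|+\frac{\log\mu_p(f_{J\to1})}{\log\big(1-(1-p)^w\big)}\Big)
\]
a non-increasing function of $p$? It is constant for anti-tribes of width $w$.
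For $w=1$ the answer is positive, as it reduces to the classical fact that
$\log_p\mu_p(f)$ is non-increasing.

\begin{thebibliography}{99}

\bibitem{AG} R. Ahlswede and P. G\'acs, Spreading of sets in product spaces and
hypercontraction of the Markov operator, \emph{Ann. Probab.} 4 (1976), 925--939.

\bibitem{ALWZ} R. Alweiss, S. Lovett, K. Wu and J. Zhang, Improved bounds for
the sunflower lemma, \emph{Ann. of Math.} 194 (2021), 795--815.

\bibitem{Be} T. Bell, The Park--Pham theorem with optimal convergence rate,
\emph{Electron. J. Combin.} 30 (2023), P2.25.

\bibitem{DS} P. Diaconis and L. Saloff-Coste, Logarithmic Sobolev inequalities
for finite Markov chains, \emph{Ann. Appl. Probab.} 6 (1996), 695--750.

\bibitem{FS} D. Falik and A. Samorodnitsky, Edge-isoperimetric inequalities and
influences, \emph{Combin. Probab. Comput.} 16 (2007), 693--712.

\bibitem{FM} Y. Filmus and D. Minzer (communicators), On the proof of Friedgut's
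DNF conjecture, arXiv:2611.40054.

\bibitem{FKNP} K. Frankston, J. Kahn, B. Narayanan and J. Park, Thresholds
versus fractional expectation-thresholds, \emph{Ann. of Math.} 194 (2021),
475--495.

\bibitem{Fr} E. Friedgut, Sharp thresholds of graph properties, and the $k$-SAT
problem, with an appendix by J. Bourgain, \emph{J. Amer. Math. Soc.} 12 (1999),
1017--1054.

\bibitem{Ha} H. Hatami, A structure theorem for Boolean functions with small
total influences, \emph{Ann. of Math.} 176 (2012), 509--533.

\bibitem{KK} J. Kahn and G. Kalai, Thresholds and expectation thresholds,
\emph{Combin. Probab. Comput.} 16 (2007), 495--502. Numbering refers to
arXiv:math/0603218.

\bibitem{KLLM} P. Keevash, N. Lifshitz, E. Long and D. Minzer,
Hypercontractivity for global functions and sharp thresholds, \emph{J. Amer.
Math. Soc.} 37 (2024), 245--279. Numbering refers to the June 2019 version,
arXiv:1906.05568.

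\bibitem{Li} Li, preprint on the fractional form of Talagrand's discrete
convexity conjecture (2026), Theorem 3.3, as described in \cite[Section 4]{Tr}.

\bibitem{Lif} N. Lifshitz, Hypergraph removal lemmas via robust sharp threshold
theorems, \emph{Discrete Analysis} 2020:11.

\bibitem{LM} C. Liu and B. Meng, Bounded relative boundary implies narrow DNF
approximation, arXiv:2609.00240.

\bibitem{Ros} R. Rossignol, Threshold for monotone symmetric properties through
a logarithmic Sobolev inequality, \emph{Ann. Probab.} 34 (2006), 1707--1725.

\bibitem{Rot} O. S. Rothaus, Logarithmic Sobolev inequalities and the spectrum
of Schr\"odinger operators, \emph{J. Funct. Anal.} 42 (1981), 110--120.

\bibitem{Tr} T. Tran, Fractional expectation thresholds and the ``second''
Kahn--Kalai conjecture, arXiv:2609.20546.

\end{thebibliography}

\end{document}
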